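# Constructing rules of small star discrepancy with a number of nodes linear in the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heinrich, Novak, Wasilkowski and Woźniakowski proved by a probabilistic argument that the inverse of the star discrepancy is linear in the dimension $d$. We make this linear dependence constructive. For each fixed $\varepsilon$, a deterministic algorithm running in time polynomial in $d$ produces $d\,\varepsilon^{-O(1)}$ points with star discrepancy at most $\varepsilon$. If real weights are allowed, the running time is polynomial in both $d$ and $1/\varepsilon$. We also construct polynomial-size weighted rules for all bounded product functions, that is, weighted pseudorandom generators with logarithmic seed length for combinatorial rectangles and Fourier shapes. One step follows Dick's use of Weil sums for integration in high dimension.

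## 1. Introduction

A *rule* $Q$ is a list of nodes $x_1,\dots,x_N$ with real weights $w_1,\dots,w_N$. We write $Q(f)=\sum_j w_jf(x_j)$ and $\|Q\|=\sum_j|w_j|$. A multiset of points is identified with the rule having equal weights $1/N$. For nodes in $[0,1)^d$, the star discrepancy is
$$D^*(Q)=\sup_{t\in(0,1]^d}\big|Q(1_{[0,t)})-t_1\cdots t_d\big|.$$
By the Hlawka–Zaremba identity, for arbitrary weights and smooth $f$,
$$\Big|Q(f)-\int_{[0,1]^d} f\Big|\le D^*(Q)\sum_{I\subseteq[d]}\|\partial_I f(\cdot_I,\mathbf 1)\|_{L^1}.\tag{1}$$

Heinrich, Novak, Wasilkowski and Woźniakowski [HNWW] showed that $O(d\varepsilon^{-2})$ equally weighted points suffice for $D^*\le\varepsilon$. For small $\varepsilon$, at least $\Omega(d\log(1/\varepsilon))$ nodes are needed even with arbitrary weights [HNWW]. Stronger lower bounds for equal weights are in [Hi, D2].

The upper bound is probabilistic. Making it efficiently constructive is a long-standing problem; see [NW], the introduction of [D1], and recently [DD].

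### Previous constructions

- Doerr, Gnewuch and Srivastav [DGS] obtain nearly the size in [HNWW] deterministically, in time exponential in $d$.
- The recent constructions of Du and Dick [DD] and Suzuki [Su] are randomized.
- Rounding to a grid of side $m\approx d/\varepsilon$ turns boxes into combinatorial rectangles $A_1\times\dots\times A_d\subseteq[m]^d$, so pseudorandom generators apply. Improving on [EGLNV, ASWZ], Lu [Lu] obtains $d^{O(1)}2^{O(\log^{3/2}(1/\varepsilon))}$ points. The generators of [GMRTV, GY] give $(d/\varepsilon)^{O(\log\log(d/\varepsilon))}$ points. Standard dimension and alphabet reductions improve this to $d^{O(1)}\varepsilon^{-O(\log\log(1/\varepsilon))}$.

To my knowledge, two questions remained open.

1. For a fixed small $\varepsilon$, can $O(d)$ points with $D^*\le\varepsilon$ be constructed deterministically in time polynomial in $d$?
2. Can any rule with $D^*\le\varepsilon$ be constructed deterministically in time polynomial in $d$ and $1/\varepsilon$? This asks whether the polynomial tractability of the integration problem (1) is constructive.

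### New results

We answer both questions affirmatively. Throughout, $\log$ is to base 2 and running times count bit operations.

**Theorem 1.** *There is an absolute constant $C$ such that, given $d\ge1$ and $0<\varepsilon\le1/4$, deterministic algorithms output rules with rational nodes and weights and with $D^*\le\varepsilon$, as follows.*

| | weights | number of nodes at most | time at most |
|---|---|---|---|
| (a) | signed, with $\Vert Q\Vert\le\varepsilon^{-C}$ | $d\,\varepsilon^{-C}$ | $(d/\varepsilon)^C$ |
| (b) | equal | $d\,\varepsilon^{-C}$ | $(d/\varepsilon)^C+\exp(\varepsilon^{-C})$ |
| (c) | equal | $d\,\varepsilon^{-C\log\log(1/\varepsilon)}$ | $d^C\varepsilon^{-C\log\log(1/\varepsilon)}$ |

In each case the number of nodes has the optimal dependence on $d$.

Let $\mathbb D$ be the closed unit disc. A *product function*, or Fourier shape, is a function $F(x)=\prod_i f_i(x_i)$ with each $f_i$ taking values in $\mathbb D$. Part (a) rests on the following result.

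**Theorem 2.** *Given $d,m\ge 2$ and $0<\varepsilon\le1/4$, one can construct deterministically, in time $(dm/\varepsilon)^{O(1)}$, a rule $Q$ on $\mathbb Z_m^d$ with $|Q(F)-\mathbb EF|\le\varepsilon$ for every product function $F$. Its number of nodes and $\|Q\|$ are $(dm/\varepsilon)^{O(1)}$.*

**Corollary 3.** *The same holds for the indicators of all sets $\{x:\sum_i g_i(x_i)\le\theta\}$, where the $g_i$ are arbitrary real functions.*

In the language of [BCG], these rules are weighted pseudorandom generators with seed length $O(\log(dm/\varepsilon))$. The best previous bounds I know, with or without weights, have an extra factor $\log\log(dm/\varepsilon)$ for rectangles [GY], and its square for product functions and halfspaces [GKM].

**What is not proved.** I do not obtain equal weights together with time polynomial in $1/\varepsilon$. Nor do I reach the exponent 2 of [HNWW]; the constant $C$ is large.

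### Method

Dick [D1] uses Weil's bound to show that Korobov's points $(n,n^2,\dots,n^d)/p \bmod 1$ integrate Hölder functions of small Fourier $\ell^1$ norm, at a cost polynomial in $d$. A product function can have exponentially large Fourier norm. We use his argument to obtain almost 4-wise independence, which we apply to a low-order approximation of the function and to a majorant of the remainder (Lemma 7).

The resulting error contracts when the coordinates are split into random blocks. An iteration exploits this contraction and proves Theorem 2. For Theorem 1, we construct a distribution on $d\,\varepsilon^{-O(1)}$ points such that the coordinatewise maximum of $\varepsilon^{-O(1)}$ independent samples is nearly uniform. We then derandomize these samples.

## 2. Tools

Finite sets carry the uniform measure. A multiset, rule or family is *explicit* if it can be listed deterministically in time polynomial in its stated size bound and the length of an entry. Constants in $O(\cdot)$ are absolute unless indicated. We often use
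$$\Big|\prod a_j-\prod b_j\Big|\le\sum|a_j-b_j|\qquad(a_j,b_j\in\mathbb D).\tag{2}$$

We quote four results.

**(W) Weil's bound** (see [D1]). If $p$ is prime and $P\in\mathbb F_p[X]$ has degree $1\le s<p$, then $|\sum_{n\in\mathbb F_p}e^{2\pi iP(n)/p}|\le(s-1)\sqrt p$.

**(E) Expanders.** For $0<\lambda\le1/2$ there is a power of 64, $D=\lambda^{-O(1)}$, with the following property. Every set $\Omega$ of square cardinality carries an explicit $D$-regular undirected multigraph $\Gamma:\Omega\times[D]\to\Omega$ whose averaging operator has $L^2$ norm at most $\lambda$ on mean-zero functions. Each $\Gamma(\cdot,e)$ is a permutation. These graphs are even powers of the Margulis–Gabber–Galil graphs [HLW, §8].

**(X) Extractors** [GUV]. A map $E:\{0,1\}^n\times\{0,1\}^\sigma\to\{0,1\}^\ell$ is a $(\kappa,\alpha)$-extractor if $E(x,y)$ is within total variation distance $\alpha$ of uniform whenever $x$ is uniform on a set of size at least $2^\kappa$ and $y$ is independent and uniform. For each fixed $\gamma>0$, all integers $1\le\kappa\le n$ and all $0<\alpha\le1/2$, there are polynomial-time computable such maps with $\sigma=O_\gamma(\log(n/\alpha))$ and $\ell\ge(1-\gamma)\kappa$. Output bits may be discarded.

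**(R) Rectangles** [GY]. There is an explicit multiset in $[m]^r$ of size $(mr/\varepsilon)^{O(\log\log(mr/\varepsilon))}$ with error at most $\varepsilon$ on all combinatorial rectangles. This is used only for Theorem 1(c).

The next three lemmas are standard.

**Lemma 4 (hashing).** *Let $M\ge2$ and let $K$ be a power of two. There is an explicit family $H$ of maps $[M]\to[K]$ with $\Pr_h(h(i)=h(j))\le2/K$ for $i\ne j$. Its size is a power of two and is $O((K\log M)^2)$.*

*Proof.* Encode $i$ as a polynomial $P_i$ over $\mathbb F_2$ of degree less than $\lceil\log M\rceil$. Let $\mathbb F$ be the smallest binary field of size at least $2K\lceil\log M\rceil$. For $y,b\in\mathbb F$, let $h(i)$ be the first $\log K$ coordinates of $bP_i(y)$ over $\mathbb F_2$. We have $P_i(y)=P_j(y)$ with probability at most $1/K$. Otherwise a collision has probability $1/K$ over $b$. ∎

**Lemma 5 (sampling).** *Let $\Omega$ be finite and $0<\alpha,\delta\le1/2$. For every $n\ge C\log(|\Omega|/(\alpha\delta))$ there is a polynomial-time computable $S:\{0,1\}^n\times\{0,1\}^\sigma\to\Omega$, with $\sigma=O(\log(n/\alpha))$, such that for each $f:\Omega\to\mathbb D$,*
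$$\Pr_x\big(|\mathbb E_yf(S(x,y))-\mathbb Ef|>\alpha\big)\le\delta.$$

*Proof.* Put $b=\lceil\log(8|\Omega|/\alpha)\rceil$. Take a $(2b,\alpha/8)$-extractor with $b$ output bits and reduce its output modulo $|\Omega|$. On any set of at least $2^{2b}$ values of $x$, the deviation $\mathbb E_yf(S(x,y))-\mathbb Ef$ has an average of modulus at most $\alpha/2$. So its real part exceeds $\alpha/2$ for fewer than $2^{2b}$ values of $x$. The same holds after multiplying $f$ by $-1$ or $\pm i$. Hence fewer than $2^{2b+2}$ values of $x$ fail. ∎

**Lemma 6 ([INW]).** *For finite $\Omega$, $n\ge2$ and $0<\alpha\le1/2$, there is an explicit multiset in $\Omega^n$ of size $|\Omega|^2(n/\alpha)^{O(\log n)}$ with error at most $\alpha$ on product functions.*

*Proof.* Let $G_0:\Omega^2\to\Omega$ be a projection. Put $G_{j+1}(\omega,e)=(G_j(\omega),G_j(\Gamma(\omega,e)))$, using (E) on the domain of $G_j$ with $\lambda=\alpha/(2n)$. By (E) and (2), the errors satisfy $\epsilon_0=0$ and $\epsilon_{j+1}\le2\epsilon_j+\lambda$. Stop at $j=\lceil\log n\rceil$. ∎

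## 3. Proof of Theorem 2

Put $k=\lceil\log(dm/\varepsilon)\rceil+1000$. We must bound size, norm and time by $2^{O(k)}$. None of the rules constructed below depends on the test function.

For the analysis, fix $F=\prod f_i$. Multiplying each $f_i$ by a scalar of modulus one, we may assume $\mu_i=\mathbb Ef_i\in[0,1]$. Put $v_i=1-\mu_i$. For $B\subseteq[d]$ define
$$F_B=\prod_{i\in B}f_i,\qquad \mu(B)=\prod_{i\in B}\mu_i,\qquad V(B)=\sum_{i\in B}v_i,\qquad\Phi(B)=\sum_{\substack{i,j\in B\\ i<j}}v_iv_j.$$
Let $e_j$ be the $j$th elementary symmetric polynomial in the variables indexed by $B$. We have
$$V\le1+2\Phi,\qquad 3e_3(v)\le V\Phi,\qquad 6e_4(v)\le\Phi^2.\tag{3}$$
The first inequality follows from $V^2\le V+2\Phi$, and the others by expansion.

### 3.1 The Korobov points

For a prime $p>d$, let $\mathcal K_p$ be the multiset of the points
$$\big(\lfloor m\{n^i/p\}\rfloor\big)_{i=1}^d\in\mathbb Z_m^d,\qquad 0\le n<p.$$
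Here $\{\cdot\}$ is the fractional part. The use of symmetric polynomials below follows [GMRTV, GY].

**Lemma 7.** *There are absolute constants $C$ and $C_0\ge2$ such that, if $0<\delta\le1/2$ and $p\ge(dm/\delta)^C$, then for every $B$,*
$$|\mathcal K_p(F_B)-\mu(B)|\le C_0\Phi(B)+\delta.$$

*Proof.* We may assume that $B\neq\emptyset$ and $\Phi=\Phi(B)\le1$. Then $V=V(B)\le3$.

*Step 1: Weil sums.* The Fourier coefficients of the indicator of an interval in $\mathbb Z_p$ have absolute sum at most $2+\ln p$. Expand a product of $s\le4$ such indicators, in distinct coordinates, and apply (W) to each nonzero frequency, as in [D1]. This shows that $s$ coordinates of $\mathcal K_p$ take prescribed values with probability within $dp^{-1/2}(2+\ln p)^4+4/p$ of $m^{-s}$.

Thus every function of at most four coordinates that is bounded by 1 is integrated with error at most
$$\delta'=m^4\big(dp^{-1/2}(2+\ln p)^4+4/p\big).$$
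This is the only property of $\mathcal K_p$ that we use.

*Step 2: a pointwise bound.* For $i\in B$ put $g_i=1-f_i(x_i)$, and define
$$P=1-e_1(g)+e_2(g)-e_3(g),$$
$$R=|e_2(g)|^2+\sum_{i<j}|g_i|^2|g_j|^2+\sum_i|g_i|^2|e_1(g)-g_i|^2.$$
We claim that $|F_B-P|=O(R)$ at every point.

Fix the point and relabel so that $|g_1|$ is largest. Put
$$s=\sum_{i>1}g_i,\qquad q=\sum_{i>1}|g_i|^2,\qquad\rho=|s|+\sqrt q.$$
Then $|g_1s|^2\le R$ and $|g_1|^2q\le R$. Also $q^2\le |g_1|^2q+2\sum_{1<i<j}|g_ig_j|^2\le2R$. The identity $s^2=2e_2(g)-2g_1s+\sum_{i>1}g_i^2$ now gives $|s|^2=O(\sqrt R)$. Therefore
$$\rho^2=O(\sqrt R),\qquad|g_1|\rho=O(\sqrt R).\tag{4}$$

If $\rho=0$, then $F_B=P$. Otherwise let $\Pi(\zeta)=\prod_{i>1}(1-\zeta g_i)=\sum_jc_j\zeta^j$. From $|1-w|^2\le\exp(-2\operatorname{Re}w+|w|^2)$ we get
$$|\Pi(\zeta)|\le\exp(|\zeta||s|+|\zeta|^2q/2).$$
Cauchy's estimate on $|\zeta|=1/\rho$ gives $|c_j|\le3\rho^j$.

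For $j=3,4$, the remainder $r_j=\Pi(1)-\sum_{i<j}c_i$ is therefore $O(\rho^j)$. Indeed, if $\rho\le1/2$ we sum the tail, and if $\rho>1/2$ we use $|\Pi(1)|\le1$. Since $F_B-P=r_4-g_1r_3$, the claim follows from (4).

*Step 3: expectations.* Under the uniform measure the $g_i$ are independent, with $\mathbb Eg_i=v_i$ and $\mathbb E|g_i|^2\le2v_i$. By (3), the three parts of $R$ have expectations at most
$$4\Phi+12e_3(v)+6e_4(v)\le17\Phi,\qquad4\Phi,\qquad\sum_i2v_i\cdot5(V-v_i)=20\Phi.$$
Both $P$ and $R$ are sums of $O(d^4)$ functions of at most four coordinates, each bounded by 16. Hence
$$|\mathcal K_p(F_B)-\mu(B)|\le|\mathcal K_p(P)-\mathbb EP|+O(\mathcal K_p(R)+\mathbb ER)=O(\Phi)+O(d^4\delta').$$
The last term is at most $\delta$ if $C$ is large enough. ∎

A suitable prime $p=(dm/\delta)^{O(1)}$ is found by trial division.

### 3.2 A base rule

We first obtain a moderate error for all product functions. Subsampling the coordinates at every scale is an idea from [GKM].

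**Lemma 8.** *Let $L$ be a power of two with $2\le L\le k^{O(1)}$. There is an explicit multiset in $\mathbb Z_m^d$ of size $2^{O(k)}$ with error $O(1/L)$ on all product functions.*

*Proof.* Let $n=\lceil\log d\rceil$. Assign the coordinates pairwise independently to cells $(t,c)\in\{0,\dots,n\}\times[L^3]$. A cell has probability $2^{-t}L^{-3}$ if $t\ge1$, and $2^{-n}L^{-3}$ if $t=0$. Random affine maps over the field of size $2^nL^3$ realize such an assignment.

For the moment, fill the coordinates in each cell from an independent point of $\mathcal K_p$, with $\delta=1/((n+1)L^4)$ in Lemma 7. The expectation of $F$ is then the average, over assignments, of $\prod_B\mathcal K_p(F_B)$, where $B$ runs over the cells. Put $V=V([d])$.

Suppose $V\le2L$. Then $\mathbb E\sum_B\Phi(B)\le V^2/(2L^3)\le2/L$. By Lemma 7 and (2), the error is $O(1/L)$.

Suppose $V>2L$. Choose $1\le t\le n$ with $L<2^{-t}V\le2L$. Let $W$ and $Z$ be the sums of $V(B)$ and $\Phi(B)$, respectively, over the cells of level $t$. Then $\mathbb EZ\le2/L$. Also $\operatorname{Var}W\le\mathbb EW=2^{-t}V$, so $\Pr(W<L/2)\le4/L$. Discarding the factors from other levels and using Lemma 7 and (2),
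$$\Big|\prod_B\mathcal K_p(F_B)\Big|\le \exp(-W)+C_0Z+1/L.$$
This has expectation $O(1/L)$. Since $\mu([d])\le\exp(-2L)$, the error is again $O(1/L)$.

Finally, for a fixed assignment, $F$ is a product function of the $(n+1)L^3$ indices of the Korobov points. Choose these indices by Lemma 6 with $\alpha=1/L$. The total size is $(2^nL^3)^2p^22^{O(\log^2k)}=2^{O(k)}$. ∎

Let $K$ be the power of two with $k\le K<2k$. Let $Y\subseteq[d]$ contain each $i$ independently with probability $v_i$, so that $\mu(B)=\Pr(Y\cap B=\emptyset)$. Put
$$\varphi(B)=\Pr(|Y\cap B|\ge2),\qquad\psi(B)=\varphi(B)^{3/4}.$$
Both functions are increasing in $B$ and at most 1.

**Lemma 9.** *For $2^{-O(k)}\le\delta\le1/2$ there is an explicit multiset $\mathcal G$ of size $2^{O(k)}$ such that, for all $B$,*
$$|\mathcal G(F_B)-\mu(B)|\le K^{-3}\psi(B)+\delta.$$

*Proof.* The number of pairs in $Y\cap B$ has mean $\Phi$. By (3), its second moment is $\Phi+6e_3(v)+6e_4(v)\le3\Phi+5\Phi^2$. Cauchy–Schwarz gives $\varphi\ge\min(1,\Phi)/8$.

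Let $\mathcal G$ consist of all sums, modulo $m$, of a point from Lemma 7 and a point from Lemma 8. In Lemma 8, take the error to be at most $\eta=K^{-12}(8C_0)^{-3}$. Translation preserves product functions and the means $\mu_i$, so both error bounds apply to $\mathcal G$. It remains to note that
$$\min(\eta,C_0\Phi)\le\min(\eta,8C_0\varphi)\le\eta^{1/4}(8C_0\varphi)^{3/4}=K^{-3}\psi.\qquad∎$$

### 3.3 Error reduction

We use a nonlinear variant of the Richardson iteration of [AKMPSV, CDRST, PV]. Its Taylor series is truncated in the manner of [Ba].

**Lemma 10.** *There is an explicit polynomial $\mathcal P$ in variables $X_B$, $B\subseteq[d]$, depending only on $d$ and $k$, with the following properties.*

1. *It is a sum of $2^{O(k)}$ terms $cX_{B_1}\cdots X_{B_s}$. Here $c$ is rational, $|c|\le1$, $s=O(k/\log k)$, and $B_1,\dots,B_s$ partition $[d]$, with empty parts allowed.*
2. *If $a(B)\in\mathbb D$ and $|a(B)-\mu(B)|\le K^{-3}\psi(B)$ for all $B$, then $|\mathcal P(a)-\mu([d])|\le2^{-k}/4$.*

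*Proof.* Take a family $H$ of maps $[d]\to[K]$ from Lemma 4. Then $|H|=k^{O(1)}$. For $h\in H$ put $B_c=B\cap h^{-1}(c)$, and define $B_{<c}$, $B_{>c}$ and $B_{\ge c}$ similarly. For a complex-valued set function $u$, define
$$(Tu)(B)=a(B)+\mathbb E_h\sum_{c=1}^Ku(B_{<c})\big[u(B_c)a(B_{>c})-a(B_{\ge c})\big].\tag{5}$$
The hypothesis forces $a(\emptyset)=1$. For $u=\mu$ the sum therefore telescopes to $\mu(B)-a(B)$, so $T\mu=\mu$.

*Step 1: contraction.* Let $\|\xi\|_\psi$ be the least constant with $|\xi(B)|\le\|\xi\|_\psi\psi(B)$ for all $B$. Put $\theta=K^{-2}$, and suppose that $\xi=u-\mu$ satisfies $\|\xi\|_\psi\le\theta$. Subtracting $T\mu=\mu$ gives
$$(Tu-\mu)(B)=\mathbb E_h\sum_c\Big(\xi(B_{<c})\big[u(B_c)a(B_{>c})-a(B_{\ge c})\big]+\mu(B_{<c})\,\xi(B_c)\,a(B_{>c})\Big).$$
The bracket has modulus at most $3\theta$, and $|a(B_{>c})|\le\mu(B_{>c})+\theta$. Hence
$$|(Tu-\mu)(B)|\le\|\xi\|_\psi\Big(4K\theta\,\psi(B)+\mathbb E_h\sum_c\psi(B_c)\mu(B\setminus B_c)\Big).$$

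Now $\sum_c\varphi(B_c)\mu(B\setminus B_c)$ is the probability that $|Y\cap B|\ge2$ and $h$ is constant on $Y\cap B$. Its average over $h$ is at most $2\varphi(B)/K$. Using $\mu\le\mu^{3/4}$ and concavity,
$$\mathbb E_h\sum_c\psi(B_c)\mu(B\setminus B_c)\le K^{1/4}\big(2\varphi(B)/K\big)^{3/4}\le2K^{-1/2}\psi(B).$$
With $\varrho=\sqrt K/12\ge2$, we conclude that
$$\|u-\mu\|_\psi\le\theta\quad\Longrightarrow\quad\|Tu-\mu\|_\psi\le\frac{\|u-\mu\|_\psi}{2\varrho}.\tag{6}$$

*Step 2: truncation.* Put $u_0=a$ and $u_{n+1}=(1-z)a+zTu_n$. Each $u_n(B)$ is a polynomial in $z$. For $|z|\le\varrho$, induction using (6) gives
$$\|u_{n+1}-\mu\|_\psi\le(1+\varrho)K^{-3}+\theta/2\le\theta.$$
Thus $|u_n([d])|\le2$ on this disc, and its coefficient of $z^j$ has modulus at most $2\varrho^{-j}$. At $z=1$, (6) gives $|u_n([d])-\mu([d])|\le\varrho^{-n}$.

Let $J=\lceil(k+4)/\log\varrho\rceil=O(k/\log k)$. Define $\mathcal P(a)$ as the sum of the coefficients of $z^0,\dots,z^J$ in $u_J([d])$. Then
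$$|\mathcal P(a)-\mu([d])|\le3\varrho^{-J}\le2^{-k}/4.$$

*Step 3: counting.* Let $N_j=(2K|H|)^j\mathrm{Cat}_j\le(8K|H|)^j$, where $\mathrm{Cat}_j$ is the Catalan number. We claim that the coefficient of $z^j$ in $u_n(B)$ is a sum of at most $N_j$ terms. Each term is $\pm|H|^{-j}$ times a product of at most $2j+1$ values of $a$, on sets partitioning $B$.

This follows by induction on $n$. The constant coefficient is $a(B)$. For $j\ge1$, (5) produces terms of the stated form, and their number is at most
$$K|H|\Big(\sum_{i+i'=j-1}N_iN_{i'}+N_{j-1}\Big)\le N_j.$$
So $\mathcal P$ has $k^{O(J)}=2^{O(k)}$ terms. The recursion for degree $j$ calls only degrees below $j$, and lists these terms in time $2^{O(k)}$. ∎

### 3.4 Short products

The next lemma applies Smolyak's construction [Sm] to samplers that share their first input. Sharing this input goes back to [NZ]. Samplers are used for weighted generators in [BCG, CL, Ho].

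**Lemma 11.** *Suppose $|\Omega|\le2^{O(k)}$, $r=O(k/\log k)$ and $\beta\ge2^{-O(k)}$. There is an explicit rule on $\Omega^r$, of size and norm $2^{O(k)}$, with error at most $\beta$ on product functions.*

*Proof.* Put $\alpha=1/k$. Choose $J=O(k/\log k)$ and then $\delta=2^{-O(k)}$ so that
$$r\alpha^{J+1}+4^r(2\alpha)^J\le\beta/2,\qquad r(J+1)\delta\,(2^{J+2r}+1)\le\beta/2.$$
For $0\le l\le J$, take a sampler $S_l$ from Lemma 5 with accuracy $\alpha^{l+1}$ and failure probability $\delta$. Use the same first input $x$, of $O(k)$ bits, for all of them. The second input of $S_l$ takes $k^{O(l+1)}$ values.

Define $M_l^x(f)=\mathbb E_yf(S_l(x,y))$. Put $\Delta_0^x=M_0^x$ and $\Delta_l^x=M_l^x-M_{l-1}^x$ for $l\ge1$. Our rule is $\mathbb E_xQ_x$, where
$$Q_x=\sum_{l_1+\dots+l_r\le J}\Delta_{l_1}^x\otimes\dots\otimes\Delta_{l_r}^x.$$
There are at most $2^{J+r}$ summands. Hence $\|Q_x\|\le2^{J+2r}$, and $Q_x$ has $k^{O(J+r)}=2^{O(k)}$ nodes.

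Fix $f_1,\dots,f_r:\Omega\to\mathbb D$. Outside a fraction $r(J+1)\delta$ of the $x$, all samplers succeed on all $f_i$. For such $x$ we have $|\Delta_l^xf_i|\le2\alpha^l$.

The sum over all $(l_i)\in\{0,\dots,J\}^r$ equals $\prod_iM_J^x(f_i)$, which is within $r\alpha^{J+1}$ of $\prod_i\mathbb Ef_i$. The terms omitted from $Q_x$ contribute at most
$$\sum_{n>J}2^{n+r}\cdot2^r\alpha^n\le4^r(2\alpha)^J.$$
So the error for these $x$ is at most $\beta/2$. The exceptional $x$ contribute at most $\beta/2$, by the bound on $\|Q_x\|$. ∎

### 3.5 Conclusion

*Proof of Theorem 2.* Let $\mathcal P$ have $M$ terms, each with at most $r=O(k/\log k)$ factors. Apply Lemma 9 with $\delta=2^{-k}/(4rM)$, and put $A(B)=\mathcal G(F_B)$.

Moving each $A(B)$ a distance at most $\delta$ towards $\mu(B)$ gives numbers $a(B)\in\mathbb D$ satisfying the hypothesis of Lemma 10. By (2),
$$|\mathcal P(A)-\mathbb EF|\le Mr\delta+2^{-k}/4=2^{-k}/2.$$

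Consider a monomial $A(B_1)\cdots A(B_s)$. It is the expectation of $F(x)$ when the coordinates of $x$ in $B_j$ are copied from the $j$th of $s$ independent points of $\mathcal G$. As a function of these $s$ points, $F(x)$ is a product function on $\mathcal G^s$.

Replace each such expectation by the rule of Lemma 11 with $\beta=2^{-k}/(2M)$. The result is a rule on $\mathbb Z_m^d$, independent of $F$, with error at most $2^{-k}\le\varepsilon$. Its size, norm and construction time are $2^{O(k)}$. ∎

*Proof of Corollary 3.* We follow [GKM]. After scaling, the set is described by inequalities $\sum_i g_i(x_i)-\theta\le0$ or $\ge1$, one for each $x$. This system has $dm+1$ unknowns and coefficients $0,\pm1$. By Cramer's rule it has an integer solution whose entries have $(dm)^{O(1)}$ bits.

The indicator therefore equals $1_I(\sum_i g_i(x_i))$ for integer-valued $g_i$ and an interval $I\subseteq\mathbb Z_M$, where $\log M=(dm)^{O(1)}$. Fourier expansion writes it as a combination of product functions whose coefficients have absolute sum $O(\log M)$. Apply Theorem 2 with error $\varepsilon/(dm)^{O(1)}$. ∎

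## 4. Proof of Theorem 1

Projection onto a subset of the coordinates does not increase $D^*$. We may thus assume $d=2^n$ with $n\ge1$.

### 4.1 An extractor for dense sets

The seed length of the next extractor does not depend on $n$. The construction follows [GW, RVW].

**Lemma 12.** *Let $0<\alpha\le1/2$ and let $\Delta\ge\log(1/\alpha)$ be an integer. There is a polynomial-time computable $(n-\Delta,9\alpha)$-extractor on $n$ bits with*
$$\sigma=O(\log(\Delta/\alpha)),\qquad\ell=\max(0,\;n-\Delta-1-\lceil\Delta/12\rceil).$$

*Proof.* The case $\ell=0$ is trivial, so assume $\ell>0$. Let $D=2^{O(\Delta)}$ be the degree in (E) for $\lambda^2=\alpha^32^{-\Delta}$. Take a sampler $S:\{0,1\}^b\times\{0,1\}^{\sigma_1}\to[D]$ with accuracy $\alpha$ and failure probability $\alpha2^{-\Delta}$. We can arrange that $\Delta+2\le b=O(\Delta)$ and $b\equiv n\pmod2$. Then $\sigma_1=O(\log(\Delta/\alpha))=O(\Delta)$.

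We apply (X) only to strings of length at most $b+\sigma_1=O(\Delta)$. With a sufficiently small absolute $\gamma$, it then outputs at least $\kappa-\Delta/12$ bits. If $n\le b$, this already proves the lemma.

Otherwise write $x=(\omega,x')\in\{0,1\}^{n-b}\times\{0,1\}^b$ and put $z=\Gamma(\omega,S(x',y))$. Let $x$ be uniform on a set $B$ of density at least $2^{-\Delta}$.

Fix $W\subseteq\{0,1\}^{n-b}$. By Chebyshev's inequality, for all but a fraction $\alpha2^{-\Delta}$ of the $\omega$, the proportion of neighbours in $W$ is within $\alpha$ of the density of $W$. Hence $\Pr_y(z\in W)$ is within $2\alpha$ of that density for all but a fraction $2\alpha2^{-\Delta}$ of all $x$. The exceptions form at most a fraction $2\alpha$ of $B$. So $z$ is $4\alpha$-close to uniform.

Call a value of $z$ *light* if its probability is less than half the uniform one. Light values have total probability at most $4\alpha$.

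The map $(\omega,x',y)\mapsto(z,x',y)$ is a bijection. Given any value of $z$ that is not light, $(x',y)$ is therefore uniform on a set of size at least $2^\kappa$, where $\kappa=b+\sigma_1-\Delta-1$. Apply (X) to $(x',y)$ with a fresh seed and error $\alpha$, and append the result to $z$.

The output is $9\alpha$-close to uniform. Its length is at least $n-\Delta-1-\Delta/12\ge\ell$. ∎

### 4.2 Sparse random subsets

We now imitate, to first order, a random subset of $[d]$ of density $p$. The sample space gets smaller as $p$ grows. This saving will pay for combining all densities.

**Lemma 13.** *Let $p,\alpha\in\{1/2,1/4,\dots\}$. There is an explicit family $(S(\omega))_{\omega\in\Omega}$ of subsets of $[d]$, with $|\Omega|$ a power of two and*
$$|\Omega|\le p^{-1}(1+dp)^{1/2}\alpha^{-O(1)},$$
*such that for all $B\subseteq[d]$, writing $\nu=p|B|$,*
$$\nu-\nu^2-19\alpha\le\Pr(S\cap B\ne\emptyset)\le\nu.$$

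*Proof.* If $dp\le1$, take $\Omega=[1/p]$ and $S(\omega)=\{\omega\}\cap[d]$.

Otherwise put $\Delta=\log(dp/\alpha)$. Let $E:[d]\times\{0,1\}^\sigma\to[Z]$, with $Z=2^\ell$, be the extractor of Lemma 12. Since $2^{n-\Delta}=\alpha/p$, we have $Z\le1/p$. The number $K=2^\sigma/(pZ)$ is a power of two satisfying
$$1\le K\le2^{\Delta/12}(\Delta/\alpha)^{O(1)}.$$
Put $M=d2^\sigma/(Z\alpha)$. Then $\log M=O(\Delta)$, and at most a fraction $\alpha$ of the fibres $E^{-1}(z)$ have more than $M$ elements.

Choose $z\in[Z]$, $c\in[K]$ and a map $h:[M]\to[K]$ from Lemma 4, independently. If $|E^{-1}(z)|>M$, let $S=\emptyset$. Otherwise identify $E^{-1}(z)$ with a subset of $[M]$, and keep the pairs $(i,y)$ that $h$ maps to $c$. Let $S$ be the set of their first coordinates. The sample space has size
$$O(ZK^3\Delta^2)\le p^{-1}2^{\Delta/4}(\Delta/\alpha)^{O(1)}\le p^{-1}2^{\Delta/2}\alpha^{-O(1)},$$
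as required.

Let $\nu_z=K^{-1}|\{(i,y)\in E^{-1}(z):i\in B\}|$. Then $\mathbb E_z\nu_z=\nu$, and the union bound gives the upper estimate.

For the lower estimate we may assume $\alpha\le\nu\le1$. Then $|B|\ge2^{n-\Delta}$, so the extractor property gives $\mathbb E_z|\nu_z-\nu|\le18\alpha$.

In a fibre of size at most $M$, one element is kept with probability $1/K$, and two given elements with probability at most $2/K^2$. By Bonferroni's inequality, $S$ meets $B$ with conditional probability at least $\max(0,\nu_z-\nu_z^2)$. This function of $\nu_z$ is 1-Lipschitz on $[0,\infty)$ and at most 1. Average over $z$ and subtract $\alpha$ for the large fibres. ∎

### 4.3 Combining sample spaces

**Lemma 14.** *Let $\Omega_1,\dots,\Omega_U$ have sizes that are powers of two, and let $\beta\in\{1/2,1/4,\dots\}$. There are an explicit set $\Omega$ and explicit measure-preserving maps $\pi_u:\Omega\to\Omega_u$ with the following properties. The size of $\Omega$ is a power of two, and*
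$$|\Omega|\le\max_u|\Omega_u|(u/\beta)^{O(1)}.$$
*For any events $A_u\subseteq\Omega_u$, with probabilities $P_u$,*
$$\Pr\Big(\bigcup_u\pi_u^{-1}A_u\Big)\ge\sum_uP_u-\sum_{u<u'}P_uP_{u'}-\beta.$$

*Proof.* First consider at most $s$ such spaces, where $s\ge2$ is a power of two. All of them are measure-preserving images of one set whose size is a power of four, at most twice the largest size. On this set take an expander with $\lambda=s^{-3}$.

Choose a uniform vertex $\omega$. Independently, choose pairwise independent uniform labels $e_1,\dots,e_s$, using affine maps over a binary field. Use $\Gamma(\omega,e_i)$ for the $i$th space. The marginals are uniform. By (E), events in two different spaces have covariance at most $s^{-3}$. The joint space is at most $s^{O(1)}$ times as large as the largest given space.

Now put $s_j=\beta^{-2^j}$. Split $[U]$ into $I_0=\{u<s_1\}$ and $I_j=\{s_j\le u<s_{j+1}\}$ for $j\ge1$. We work backwards from the last nonempty group, starting with a one-point space. Let $\Xi_j$ combine the spaces $\Omega_u$, $u\in I_j$, and the space $\Xi_{j+1}$ as above, with $s=s_{j+1}$. Put $\Omega=\Xi_0$.

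For $u\in I_j$ we have $s_1\cdots s_{j+1}\le s_{j+1}^2\le(u/\beta)^4$. This gives the size bound.

Identify the events with their preimages. For $u\in I_j$, the set $\bigcup_{u'>u}A_{u'}$ is a union of events from the other spaces in group $j$ and one event in $\Xi_{j+1}$. Thus
$$\Pr\Big(A_u\setminus\bigcup_{u'>u}A_{u'}\Big)\ge P_u-P_u\sum_{u'>u}P_{u'}-s_{j+1}^{-2}.$$
Sum over $u$, and use $|I_j|\le s_{j+1}$ and $\sum_{j\ge0}s_{j+1}^{-1}\le\beta$. ∎

### 4.4 An approximate root of the uniform distribution

**Proposition 15.** *Let $L\ge2$ be a power of two and $r=L^3$. In time $(dL)^{O(1)}$ one can construct rational points $x(\omega)\in[0,1)^d$, $\omega\in\Omega$, where $|\Omega|\le dL^{O(1)}$ is a power of two, such that $q(t)=\Pr(x(\omega)\in[0,t))$ satisfies*
$$|q(t)^r-t_1\cdots t_d|=O(1/L)\qquad\text{for all }t\in(0,1]^d.$$

*Proof. Step 1: the levels.* For $u\ge1$ put
$$j(u)=\Big\lfloor\frac{u-1}{L}\Big\rfloor,\qquad b_u=\frac{2^{j(u)}}{dL},\qquad s_u=b_1+\dots+b_u,\qquad\xi_u=\Big(1-\frac1{dL}\Big)^{dLs_u},$$
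with $s_0=0$ and $\xi_0=1$. Let $U$ be the first index with $s_U\ge\log L$. Then $U=O(L\log(dL))$. Since $s_{u-1}\ge(2^{j(u)}-1)/d$,
$$b_u\le(s_{u-1}+1/d)/L\le1\qquad(u\le U).\tag{7}$$
The $\xi_u$ are rationals with $(dL)^{O(1)}$ bits. Moreover $-\ln\xi_u=\tau s_u$, where $\tau\in[1,1+1/L]$ does not depend on $u$.

*Step 2: the points.* For each $u\le U$, apply Lemma 13 with $p_u=b_u/r$ and with $\alpha_u$ the largest power of $1/2$ not exceeding $L^{-4}u^{-2}$. This gives random sets $S_u$ on spaces of size
$$|\Omega_u|\le d\,2^{-j(u)/2}(uL)^{O(1)}.$$
Combine these spaces by Lemma 14 with $\beta=L^{-4}$. Since $u\le L(j(u)+1)$,
$$|\Omega|\le dL^{O(1)}\max_{j\ge0}2^{-j/2}(j+1)^{O(1)}=dL^{O(1)}.$$
Define $x_i(\omega)=\max\{\xi_u:i\in S_u\}$, where the maximum of the empty set is 0.

*Step 3: the volume.* Fix $t$. Put $B_u=\{i:t_i\le\xi_u\}$ and $u_i=|\{u\in[U]:t_i\le\xi_u\}|$, and let
$$W=\sum_ub_u|B_u|=\sum_is_{u_i}.$$
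If some $u_i=U$, then both $\prod t_i$ and $e^{-W}$ are at most $1/L$. Otherwise $\xi_{u_i+1}<t_i\le\xi_{u_i}$ for all $i$, and (7) gives
$$W\le-\ln\prod t_i\le(1+1/L)\big(W+(W+1)/L\big)\le W+3(W+1)/L.$$
Since $(W+1)e^{-W}\le1$, in both cases
$$\Big|\prod t_i-e^{-W}\Big|\le3/L.\tag{8}$$

*Step 4: the probability.* We have $x(\omega)\in[0,t)$ exactly when $S_u\cap B_u=\emptyset$ for every $u$. Put $\nu=W/r=\sum_up_u|B_u|$. The union bound and Lemmas 13 and 14 give
$$\nu-\nu^2-O(L^{-4})\le1-q(t)\le\nu.$$
Thus $|q(t)-e^{-\nu}|\le\nu^2+O(L^{-4})$. If $W\le L$, then (2) yields
$$|q(t)^r-e^{-W}|\le W^2/r+O(rL^{-4})=O(1/L).\tag{9}$$

This estimate for the avoidance probability holds for arbitrary sets $B_u$, whether or not they come from a box. If $W>L$, delete elements from the $B_u$ until their total weight lies in $(L-1,L]$. This is possible by (7), and it can only increase the avoidance probability. Hence $q(t)^r\le e^{1-L}+O(1/L)$, and again $|q(t)^r-e^{-W}|=O(1/L)$.

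Together with (8), this proves the proposition. ∎

### 4.5 Conclusion

Let $L\ge4$ be a power of two and take the points of Proposition 15. Repeating each point if necessary, assume that $|\Omega|$ is a power of four. Take an expander $\Gamma$ on $\Omega$ with $\lambda=L^{-4}$ and degree $D=L^{O(1)}$.

Let $Q'$ be any rule on $[D]^r$ with error at most $1/L$ on combinatorial rectangles. None of the parameters of $Q'$ depends on $d$.

For each $\omega\in\Omega$ and each node $y=(y_1,\dots,y_r)$ of $Q'$, of weight $w_y$, give $Q$ the node
$$\max_{1\le j\le r}x(\Gamma(\omega,y_j))\qquad\text{with weight}\qquad w_y/|\Omega|.$$
The maximum is taken coordinatewise. Then $Q$ has at most $dL^{O(1)}$ times as many nodes as $Q'$, and $\|Q\|=\|Q'\|$. If $Q'$ has equal weights, so does $Q$.

Fix $t$. Let $A_\omega=\{e\in[D]:x(\Gamma(\omega,e))\in[0,t)\}$ and $q_\omega=|A_\omega|/D$. The node above lies in $[0,t)$ exactly when $y\in A_\omega^r$. Hence
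$$|Q(1_{[0,t)})-\mathbb E_\omega q_\omega^r|\le1/L.$$
By (2) and (E),
$$\mathbb E_\omega|q_\omega^r-q(t)^r|\le r\,\mathbb E_\omega|q_\omega-q(t)|\le r\lambda=1/L.$$
Proposition 15 now gives $D^*(Q)=O(1/L)$. Choose $L=O(1/\varepsilon)$ so that this is at most $\varepsilon$.

It remains to supply $Q'$.

**(a)** Use Theorem 2. The size, norm and construction time of $Q'$ are $L^{O(1)}$.

**(b)** There are at most $2^{Dr}$ rectangles. By Hoeffding's inequality and a union bound, some multiset of $O(DrL^2)$ points has error at most $1/L$ on all of them. Exhaustive search finds one in time $\exp(L^{O(1)})$.

**(c)** Use (R). The size and construction time of $Q'$ are $L^{O(\log\log L)}$.

This proves Theorem 1. ∎

The same argument shows what would suffice for equal weights in Theorem 1(a): an equal-weight version of Theorem 2 for combinatorial rectangles.
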